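\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}

\begin{document}
\title[Constant mean curvature spheres with slow decay]{On Constant Mean Curvature Spheres in Isolated Systems with Arbitrarily Slow Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Huisken--Yau construction to asymptotically flat $3$-manifolds with nonnegative scalar curvature and any positive decay rate $\tau$. The mass may be infinite. Unless the manifold is Euclidean, its end has a foliation whose leaves are strictly stable constant mean curvature spheres on a definite proportion of all scales, and we find the optimal proportion. For maximal vacuum data, all large leaves have constant mean curvature when $\tau\ge 1/2$, and this can fail for each $\tau<1/2$. The main tool is a monotonicity formula for the Hawking mass corrected by the displacement of the center of mass.
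\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, connected, complete Riemannian $3$-manifold whose boundary is either empty or a compact minimal surface. We call it asymptotically flat (AF) of rate $\tau\in(0,1)$ if the complement of a compact set is identified with the complement of a ball in $\R^3$, and
\begin{equation}\label{AF}
\partial^l(g_{ij}-\delta_{ij})=O(|x|^{-\tau-l}),\qquad 0\le l\le3.
\end{equation}
We write $R$ for the scalar curvature and $B_r$ for the compact region inside $\{|x|=r\}$. A maximal vacuum initial data set of rate $\tau$ is such a manifold together with a symmetric two-tensor $K$ satisfying
\[
\operatorname{tr}_gK=0,\quad \operatorname{div}_gK=0,\quad R=|K|_g^2,\quad \partial^lK=O(|x|^{-1-\tau-l})\ \ (l\le 2).
\]
These data have $R\ge0$, as do all maximal data with nonnegative energy density. A closed surface of constant mean curvature (CMC) is strictly stable if the second variation of area is positive definite on volume preserving variations. The Hawking mass of a closed surface is
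\[
m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\left(1-\frac1{16\pi}\int_\Sigma H^2\,d\sigma_g\right).
\]

Huisken and Yau \cite{HY}, and Ye \cite{Ye}, showed that an end asymptotic to Schwarzschild with positive mass is foliated by stable CMC spheres. The leaves locate the center of mass of the system. Huang \cite{H1} identified this center with the Hamiltonian center of mass and with a flux integral of the Einstein tensor. The hypotheses for the foliation were relaxed by Metzger \cite{Metzger}, Huang \cite{H2}, and Nerz \cite{Nerz}. Nerz needs only $\tau>1/2$, $R=O(|x|^{-3-\eta})$ for some $\eta>0$, and nonzero ADM mass. Eichmair and Koerber \cite{EK} gave a proof in all dimensions, and proved global uniqueness in dimension three when $R\ge 0$. For $R\ge0$ the leaves are also isoperimetric \cite{CESY}.

All of these results require $\tau>1/2$. This is the range in which the ADM mass $m$ is defined \cite{Bartnik}, and in which terms quadratic in $g-\delta$, of size $r^{-2\tau}$, are negligible against $m/r$. Nerz \cite{Nerz} suggested for this reason that the decay assumptions cannot be weakened. However, there are many vacuum data with slower decay \cite{CK,SW}, and they are natural for the evolution problem: Minkowski space is stable at the rate $1/2$ by work of Bieri \cite{Bieri}, and at every positive rate by work of Shen \cite{Shen}. For such data the mass may be infinite and the Hamiltonian center of mass need not exist. To our knowledge, it was not known whether a given compact set is enclosed by even one stable CMC sphere.

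The purpose of this paper is to determine how much of the foliation survives at each decay rate.

\begin{THM}\label{Main}
Assume that $(M,g)$ is AF of rate $\tau>0$, has $R\ge0$, and is not isometric to $\R^3$. Let $\beta\in(0,1)$. Then there are a Lipschitz foliation $\{\Sigma_r\}_{r\ge r_0}$ of the end by smooth spheres, a closed set $\N\subset[r_0,\infty)$, and a constant $C$ with the following properties.
\begin{itemize}
\item[(1)] There is a $\beta$-Lipschitz curve $\xi(r)\in\R^3$ with $|\xi(r)|\le\beta r$ such that $r^{-1}(\Sigma_r-\xi(r))$ is $O(r^{-\tau})$-close in $C^2$ to the unit sphere.
\item[(2)] For $r\notin\N$, the leaf $\Sigma_r$ is a strictly stable CMC sphere, and it depends smoothly on $r$.
\item[(3)] As $r\to\infty$, $m_H(\Sigma_r)$ has a limit in $(0,\infty]$. Moreover,
\begin{align}
\int_{\N\cap[r_0,r]}\frac{ds}{s}&\le\frac1\beta\log m_H(\Sigma_r)+C,\label{BadSet}\\
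m_H(\Sigma_r)&\le C\left(\int_1^rs^{-2\tau}\,ds+\int_{B_{2r}}R\,d{\rm vol}_g\right).\label{Growth}
\end{align}
\end{itemize}
\end{THM}

The upper logarithmic density of $\N$ is the upper limit of the left hand side of \eqref{BadSet} divided by $\log r$. Since $R=O(|x|^{-2-\tau})$, it is at most $(1-\tau)/\beta$. This is less than one when $\beta>1-\tau$. In particular, \emph{at every positive decay rate, every compact set is enclosed by a strictly stable CMC sphere}. For maximal vacuum data of rate $\tau<1/2$, the density is at most $(1-2\tau)/\beta$. Taking $\beta$ near $1$, we see that the CMC leaves then occupy a proportion of the scales as close to $2\tau$ as we wish. At the critical rate they occupy all large scales.

\begin{THM}\label{Critical}
In Theorem \ref{Main}, assume that $\tau=1/2$, $R=O(|x|^{-3})$ and $\partial R=O(|x|^{-4})$. Then the foliation can be chosen so that $\N$ is bounded and $\xi(r)=o(r)$. In particular, the end of every non-Euclidean maximal vacuum initial data set of rate $1/2$ is foliated by strictly stable CMC spheres, whether or not the mass is finite.
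\end{THM}

Both theorems are sharp.

\begin{THM}\label{Sharp}
Let $0<\tau<1/2$ and $0<\beta\le1$, and let $q\in(\beta,2)$ with $q\ge1-2\tau$. There are a maximal vacuum initial data set on $\R^3$ of rate $\tau$, whose metric is AF of rate $2\tau$, and a set $\mathcal R\subset(1,\infty)$ of upper logarithmic density at least $(1-2\tau)/q$, with the following property. If $r_i\in\mathcal R$ and $r_i\to\infty$, there are no CMC surfaces $\Sigma_i$ for which $r_i^{-1}\Sigma_i$ converges in $C^2$ to a unit sphere with center $\xi$, $|\xi|\le\beta$.
\end{THM}

Letting $q$ decrease to $\beta$ shows that neither of the density bounds $(1-2\tau)/\beta$ and $(1-\tau)/\beta$ can be improved when it is less than one. Taking $\beta=1$ gives, for each $\tau<1/2$, vacuum data whose end has no foliation by asymptotically round CMC spheres. We make no uniqueness claim for the foliation in Theorem \ref{Main}, and we do not treat metrics that approach $\delta$ without a rate.

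We now describe the idea. Near each large Euclidean sphere, with center $\xi$ and radius $r$, there is a surface whose mean curvature is constant up to a first spherical harmonic $-3r^{-1}p\cdot y$. In the asymptotically Schwarzschild case, Huang's computation \cite{H1} gives $p\approx2m(C_{\rm cm}-\xi)/r^2$, where $C_{\rm cm}$ is the center of mass. Thus the quantity
\[
2m_H-r|p|\ \approx\ 2m\left(1-\frac{|C_{\rm cm}-\xi|}{r}\right)
\]
is positive when the sphere contains the center of mass. Its left hand side makes sense at any decay rate. We enlarge the sphere while moving its center in the direction of $p$ with speed $\beta$, and we show that this quantity grows like $r^\beta$ for as long as the sphere fails to be a stable CMC surface. The mass grows sublinearly, so this cannot continue for long. The difficulty is that the quadratic terms are no longer errors. We compute them and show that they have the same signs as the contribution of nonnegative matter (Lemma \ref{Key}).

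The reduction to a finite dimensional family of spheres follows \cite{Ye,BE,EK}, and the role of the first moment of $R$ in that reduction appears in \cite{CE,EK}. Monotonicity of the Hawking mass along CMC surfaces is due to Bray \cite{Bray}. Balanced conformal coordinates were used on stable CMC spheres by Christodoulou and Yau \cite{CY}, and perturbatively by Sun \cite{Sun}. Our positivity argument adapts the spinor method of Witten \cite{Witten} in the form given by Hijazi, Montiel and Zhang \cite{HMZ}.

Section 2 sets up the approximate spheres. In Section 3 we expand their Jacobi operator to second order, and in Section 4 we derive the monotonicity formula. Section 5 shows that the monotone quantity is positive somewhere. Theorems \ref{Main} and \ref{Critical} are proved in Section 6, and Theorem \ref{Sharp} in Section 7.

\section{The Approximate Spheres}

In Sections 2--6, $(M,g)$ and $\beta$ are as in Theorem \ref{Main}. We write $\eps=r^{-\tau}$ and always take $r$ large. Constants depend only on $(M,g)$, the chart, and $\beta$. Let $y$ be the position vector of the unit sphere $S^2$.

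\begin{lemma}\label{LS}
For $r$ large and $|\xi|<\frac12(1+\beta)r$, there are $w\in C^\infty(S^2)$, $h\in\R$ and $p\in\R^3$, depending smoothly on $(\xi,r)$, such that the sphere $\Sigma(\xi,r)$ parametrized by
\[
X(y)=\xi+r(1+w(y))\,y
\]
has mean curvature $r^{-1}(h-3p\cdot y)$. They satisfy
\[
\|w\|_{C^{2,1/2}}+r\|\partial_{(\xi,r)}w\|_{C^{2,1/2}}+|h-2|+|p|\le C\eps.
\]
\end{lemma}

\begin{proof}
This is the usual Lyapunov--Schmidt reduction; compare \cite[Section 2]{EK}. On a fixed neighborhood of $S^2$, the metric $g_{ij}(\xi+rz)\,dz^idz^j$ is $O(\eps)$-close to $\delta$ in $C^3$, and its derivatives under $r\partial_{(\xi,r)}$ are $O(\eps)$ in $C^2$. We look for $w$ in the span of the spherical harmonics of degree at least two, and require the component of the mean curvature in this span to vanish. At the Euclidean metric the linearization is $-\Delta-2$, which is invertible on this span. The implicit function theorem gives $w$. Differentiating the equation gives the bound on $\partial_{(\xi,r)}w$, and elliptic regularity gives smoothness.
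\end{proof}

Let $4\pi\varrho^2$ be the area of $\Sigma=\Sigma(\xi,r)$, so that $\varrho=r(1+O(\eps))$. Unless we say otherwise, quantities on $\Sigma$ are computed in the rescaled metric $\varrho^{-2}g$. These include the induced metric $\gamma$, the mean curvature $H$, the traceless second fundamental form $\mathring A$, the Gauss curvature $K_\Sigma$, and $R$. We write $\av{\cdot}$ for the average with respect to $\gamma$, and set
\[
d=1-\tfrac14\av{H^2},\qquad W=\tfrac12\big(R+|\mathring A|^2\big)\ge0.
\]
The Hawking mass with respect to $g$ is $m_H(\Sigma)=\varrho d/2$. The quantities $H-2$, $K_\Sigma-1$, $\mathring A$, $W$ and $d$ are all $O(\eps)$. We identify $\Sigma$ with $S^2$ through $X$.

\begin{lemma}\label{Conf}
There are a diffeomorphism $\varphi:\Sigma\to S^2\subset\R^3$ and a function $u$ such that $\gamma=e^{2u}\gamma_0$, where $\gamma_0$ is the pullback of the round metric by $\varphi$, and
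\[
\av{\varphi}=0,\qquad \|\varphi-y\|_{C^2}+\|u\|_{C^1}+r\|\partial_{(\xi,r)}u\|_{C^1}\le C\eps .
\]
\end{lemma}

\begin{proof}
Consider the smooth map that takes $(\varphi,u)\in C^{2,1/2}\times C^{1,1/2}$ to the metric $e^{2u}\gamma_0\in C^{1,1/2}$ and the mean of $\varphi$ in that metric. At $(y,0)$, the derivative of the first component is onto, since $S^2$ has no transverse traceless tensors. Its kernel is parametrized by the conformal Killing fields, and the derivative of the second component maps this kernel onto $\R^3$. Hence the map has a smooth local right inverse. The estimates follow because $\gamma$ is $O(\eps)$-close to the round metric and $r\partial_{(\xi,r)}\gamma=O(\eps)$, both in $C^{1,1/2}$.
\end{proof}

With $\bar H=\av H$, we have
\begin{equation}\label{Hexp}
H=\bar H-3p\cdot\varphi+O(\eps|p|),\qquad \bar H^2=4(1-d)+O(|p|^2).
\end{equation}

From now on $\av{\cdot}_0$, $\nabla$, $\Delta$ and spherical harmonics refer to $\gamma_0$, and $\|\cdot\|$ is the $H^1$ norm. Let $\Lambda={\rm span}\{1,\varphi^1,\varphi^2,\varphi^3\}$, and let $\Pi$ be the projection onto the harmonics of degree at least two. Put
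\[
v=\Pi u,\qquad n=e^{2u}-1-2u.
\]
Since $\av\chi=\av\chi_0$ for $\chi\in\Lambda$, we have
\begin{equation}\label{Low}
\av{u\chi}_0=-\tfrac12\av{n\chi}_0\qquad\mbox{for all }\chi\in\Lambda .
\end{equation}
In particular $u-v\in\Lambda$ has size $O(\|u\|^2)$. We define
\[
S=\av W+\av{|\nabla v|^2-2v^2}_0,\qquad E=|d|+|p|+S.
\]
Then $S$ is comparable to $\av W+\|u\|^2$, and $E=O(\eps)$. We will measure errors against $E$, and not against a power of $r$. This is what allows $\tau$ to be small.

\section{The Jacobi Operator}

By the Gauss equation, the linearized mean curvature operator of $\Sigma$ is
\[
L=-\Delta_\gamma+K_\Sigma-\tfrac34H^2-W.
\]
Let $B(f_1,f_2)=\av{f_1Lf_2}$, and let $\Lambda^\perp\subset H^1$ be the $L^2(\gamma)$-orthogonal complement of $\Lambda$. Since $B$ is $O(\eps)$-close to the form of $-\Delta-2$, it is uniformly positive definite on $\Lambda^\perp$. So each $\psi\in\Lambda$ determines a unique $\hat\psi\in\psi+\Lambda^\perp$ that is $B$-orthogonal to $\Lambda^\perp$. Moreover, $\|\hat\psi-\psi\|\le C\eps\|\psi\|$, because $L\psi$ is constant up to $O(\eps\|\psi\|)$. Define
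\[
Q(\psi,\chi)=B(\hat\psi,\hat\chi),\qquad\psi,\chi\in\Lambda.
\]
If $\psi_f$ denotes the $L^2(\gamma)$-projection of $f$ onto $\Lambda$, then
\begin{equation}\label{Schur}
Q(\psi_f,\chi)=\av{\hat\chi\,Lf}.
\end{equation}
A function of mean zero has the form $b\cdot\hat\varphi+\eta$ with $b\in\R^3$ and $\eta\in\Lambda^\perp$. Hence a CMC sphere $\Sigma(\xi,r)$ is strictly stable if the matrix $Q(\varphi^i,\varphi^j)$ is positive definite.

For $\psi=a+b\cdot\varphi\in\Lambda$, let
\begin{align}
F_\psi&=\Pi\big(\psi(-\Delta-6)v+4av\big),\notag\\
T(\psi,\psi)&=\av{\big(6(b\cdot\varphi)^2+4a\,b\cdot\varphi-2|b|^2\big)v^2}_0+\av{F_\psi\,(-\Delta-2)^{-1}F_\psi}_0.\label{Tdef}
\end{align}
We extend $T$ to a symmetric bilinear form on $\Lambda$, and set
\[
\T(\psi,\chi)=\av{W\psi\chi}+T(\psi,\chi).
\]
Note that $\T(1,1)=S$, and that $\T(\psi,\chi)=O(S)$ for bounded $\psi,\chi$.

\begin{prop}\label{Expansion}
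For bounded $\psi,\chi\in\Lambda$,
\[
Q(\psi,\chi)=-2\av\psi_0\av\chi_0+\av{(3d+9p\cdot\varphi)\psi\chi}_0-\T(\psi,\chi)+O(\eps^{1/2}E).
\]
\end{prop}

\begin{proof}
By polarization we may take $\chi=\psi=a+b\cdot\varphi$. The Dirichlet integral is conformally invariant and $e^{2u}K_\Sigma=1-\Delta u$. Therefore
\[
B(f,f)=B_0(f)+\av{Vf^2}_0,\qquad B_0(f)=\av{|\nabla f|^2-2f^2}_0,
\]
where, by \eqref{Hexp},
\begin{align*}
V&=(-\Delta-6)u-3n+e^{2u}Z,\\
Z&=3-\tfrac34H^2-W=3d+9p\cdot\varphi-W+O(\eps|p|).
\end{align*}
We have $V=2+e^{2u}(K_\Sigma-\frac34H^2-W)=O(\eps)$. Since $0\le W\le C\eps$, we also have $\|Z\|_{L^2}^2\le C\eps E$.

The operator $-\Delta-6$ annihilates harmonics of degree two, so
\[
(-\Delta-6)\psi^2=-6a^2-2|b|^2-8a\,b\cdot\varphi\in\Lambda.
\]
Using \eqref{Low} and then $n=2u^2+O(|u|^3)$, we obtain
\begin{align}
\av{V\psi^2}_0&=-\av{\big(3(b\cdot\varphi)^2+2a\,b\cdot\varphi-|b|^2\big)n}_0+\av{Z\psi^2}\notag\\
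&=-\av{\big(6(b\cdot\varphi)^2+4a\,b\cdot\varphi-2|b|^2\big)v^2}_0\label{First}\\
&\qquad+\av{(3d+9p\cdot\varphi)\psi^2}_0-\av{W\psi^2}+O(\eps E).\notag
\end{align}

Next, $Q(\psi,\psi)$ is the minimum of $B(\psi+\eta,\psi+\eta)$ over $\eta\in\Lambda^\perp$. Each such $\eta$ is uniquely of the form $\zeta-\psi_\zeta$ with $\zeta=\Pi\zeta$. Here $\psi_\zeta=O(\|u\|\|\zeta\|)$, and
\[
\av{\psi_\zeta}_0=\av\zeta=2\av{v\zeta}_0+O(\eps\|u\|\|\zeta\|).
\]
Since $B_0$ is diagonal in spherical harmonics and vanishes in degree one,
\begin{align*}
B_0(\psi+\eta)&=-2\big(a-\av\zeta\big)^2+B_0(\zeta)\\
&=-2a^2+8a\av{v\zeta}_0+B_0(\zeta)+O\big(\eps(E+\|\zeta\|^2)\big).
\end{align*}
The bounds on $V$ and $Z$ give
\[
\av{V(\psi+\eta)^2}_0=\av{V\psi^2}_0+2\av{\zeta\psi(-\Delta-6)v}_0+O\big(\eps^{1/2}(E+\|\zeta\|^2)\big).
\]
Adding these two identities,
\[
B(\psi+\eta,\psi+\eta)=-2a^2+\av{V\psi^2}_0+B_0(\zeta)+2\av{F_\psi\zeta}_0+O\big(\eps^{1/2}(E+\|\zeta\|^2)\big).
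\]
We have $B_0(\zeta)\ge c\|\zeta\|^2$ and $\|F_\psi\|_{H^{-1}}^2\le CE$. So the minimizers, with or without the error term, satisfy $\|\zeta\|^2\le CE$. The minimum of $B_0(\zeta)+2\av{F_\psi\zeta}_0$ is $-\av{F_\psi(-\Delta-2)^{-1}F_\psi}_0$. Together with \eqref{First}, this proves the proposition.
\end{proof}

The form $T$ is indefinite in general. Nevertheless, it satisfies two inequalities that are obvious for $\av{W\psi\chi}$. For a unit vector $e$, write $\varphi_e=e\cdot\varphi$.

\begin{lemma}\label{Key}
We have $|\T(1,\varphi_e)|\le S$ and $\T(\varphi_e,\varphi_e)\le S$. Consequently, for $0\le s\le\theta\le1$,
\begin{equation}\label{Dominant}
\T(1+s\varphi_e,\,1-\theta\varphi_e)\ge(1-\theta)S.
\end{equation}
\end{lemma}

\begin{proof}
The first two inequalities bound the left hand side of \eqref{Dominant} below by $(1-(\theta-s)-s\theta)S=(1-\theta)(1+s)S$. Since $W\ge0$, it remains to prove them for $T$, with $T(1,1)$ in place of $S$.

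Take orthonormal real spherical harmonics with axis $e$. They split into chains $\{Y_l\}_{l\ge|m|}$ of fixed order $m$, and within a chain
\[
\varphi_eY_l=A_lY_{l+1}+A_{l-1}Y_{l-1},\qquad A_l^2=\frac{(l+1)^2-m^2}{4(l+1)^2-1}\le\alpha_l:=\frac{(l+1)^2}{4(l+1)^2-1}.
\]
The three forms in question are sums over the chains, so we may assume $v=\sum_{l\ge2}v_lY_l$. Let
\[
\lambda_l=l(l+1),\quad\mu_l=\lambda_l-2=(l-1)(l+2),\quad x_l=A_{l-1}v_{l-1},\quad z_l=A_lv_{l+1}.
\]
For $\psi=a+b\varphi_e$ and $l\ge2$, the $l$-th coefficient of $F_\psi$ is
\[
a\mu_lv_l+b\big((l-3)(l+2)x_l+(l-1)(l+4)z_l\big).
\]
Substituting in \eqref{Tdef} gives
\[
T(1,1)=\sum_{l\ge2}\mu_lv_l^2,\qquad T(1,\varphi_e)=2\sum_{l\ge2}(l-1)(l+3)A_lv_lv_{l+1}.
\]
We have $4(l-1)^2(l+3)^2\alpha_l\le\mu_l\mu_{l+1}$, because with $k=l+1$ this reads $4k^2(k^2-4)\le(k^2-1)(4k^2-1)$. Hence
\[
|T(1,\varphi_e)|\le\tfrac12\sum_{l\ge2}\big(\mu_lv_l^2+\mu_{l+1}v_{l+1}^2\big)\le T(1,1).
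\]

For the second inequality, \eqref{Tdef} gives
\begin{multline*}
T(\varphi_e,\varphi_e)+2\sum_{l\ge2}v_l^2\\
=6z_1^2+\sum_{l\ge2}\left(6(x_l+z_l)^2+\frac{\big((l-3)(l+2)x_l+(l-1)(l+4)z_l\big)^2}{(l-1)(l+2)}\right).
\end{multline*}
The coefficient of $2x_lz_l$ is $(l-2)(l+3)\ge0$. Using $2x_lz_l\le x_l^2+z_l^2$ and collecting terms, we bound the right hand side by $\sum_{k\ge2}(c_k^+A_k^2+c_k^-A_{k-1}^2)v_k^2$, where
\[
c_k^+=2\lambda_k-6+\frac{12}k,\qquad c_2^-=6,\qquad c_k^-=2\lambda_k-6-\frac{12}{k+1}\quad(k\ge3).
\]
These numbers are positive, and $A_k^2,A_{k-1}^2\le\alpha_{k-1}$. For $k=2$, the coefficient of $v_k^2$ is at most $18\cdot\frac4{15}<\lambda_2$. For $k\ge3$, it is at most
\[
\frac{k^2}{4k^2-1}\left(4\lambda_k-12+\frac{12}{\lambda_k}\right)\le\frac{k^2(4\lambda_k-11)}{4k^2-1}\le\lambda_k,
\]
since $12\le\lambda_k\le11k^2$. Therefore $T(\varphi_e,\varphi_e)\le\sum(\lambda_k-2)v_k^2=T(1,1)$.
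\end{proof}

\section{The Monotonicity Formula}

Let $t=\log r$, and let a dot denote the derivative in $t$. We consider a path of spheres $\Sigma(\xi(r),r)$ with \emph{velocity} $b=d\xi/dr$, $|b|\le1$. Its normal speed in the rescaled metric is
\begin{equation}\label{Lapse}
f=\varrho^{-1}g(\dot X,\nu)=1+b\cdot\varphi+O(\eps),
\end{equation}
where $\nu$ is the outward $g$-unit normal. More generally, Lemma \ref{LS} shows that the linear map $(\dot r/r,\dot\xi/r)\mapsto\psi_f\in\Lambda$ is $O(\eps)$-close to $(a,b)\mapsto a+b\cdot\varphi$.

\begin{prop}\label{Evolution}
With $\psi=1+b\cdot\varphi$,
\begin{align}
\dot d&=-d+\T(\psi,1)+O(\eps^{1/2}E),\label{ddot}\\
\dot p&=-2p-d\,b+\T(\psi,\varphi)+O(\eps^{1/2}E).\label{pdot}
\end{align}
\end{prop}

\begin{proof}
Differentiate the formula $r^{-1}(h-3p\cdot y)$ for the mean curvature along the path. The tangential part of $\dot X$ corresponds to the vector field $b-(b\cdot y)y+O(\eps)$ on $S^2$. After rescaling, we find that for some constant $c$,
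\begin{equation}\label{Lf}
Lf=c-3(\dot p-p)\cdot\varphi+3p\cdot\big(b-(b\cdot\varphi)\varphi\big)+O\big(\eps(|p|+|\dot p|)\big).
\end{equation}
The function $\hat\chi-\chi$ has mean zero and size $O(\eps)$. So \eqref{Schur} gives
\begin{equation}\label{Pairing}
Q(\psi_f,\chi)=\av{\chi Lf}+O\big(\eps(|p|+|\dot p|)\big)
\end{equation}
for bounded $\chi\in\Lambda$. Take $\chi=\varphi^i$. The third term in \eqref{Lf} is even in $\varphi$, so
\begin{equation}\label{Qp}
Q(\psi_f,\varphi)=p-\dot p+O\big(\eps(|p|+|\dot p|)\big).
\end{equation}
On the other hand, $\psi_f=\psi+O(\eps)$, and Proposition \ref{Expansion} gives
\[
Q(\psi_f,\varphi)=d\,b+3p-\T(\psi,\varphi)+O(\eps^{1/2}E).
\]
These two identities show that $|\dot p|\le CE$, and then they give \eqref{pdot}.

Since $\int H^2$ is scale invariant, $4\dot d=-\av{2HLf+H^3f}$. Let $a=\av f=1+O(\eps)$. By \eqref{Hexp}, \eqref{Lf} and \eqref{Pairing},
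\[
\av{HLf}=\bar HQ(\psi_f,1)+O(\eps E),\qquad \av{H^3f}=\bar H^3a-12p\cdot b+O(\eps E).
\]
Proposition \ref{Expansion} gives $Q(\psi_f,1)=-2a+3ad+3p\cdot b-\T(\psi,1)+O(\eps^{1/2}E)$. Using \eqref{Hexp} once more,
\begin{align*}
4\dot d&=-\bar H\big(2Q(\psi_f,1)+\bar H^2a\big)+12p\cdot b+O(\eps E)\\
&=-\bar H\big(2ad+6p\cdot b-2\T(\psi,1)\big)+12p\cdot b+O(\eps^{1/2}E).
\end{align*}
Since $\bar H=2+O(\eps)$, this is \eqref{ddot}.
\end{proof}

We define the \emph{corrected mass} of $\Sigma(\xi,r)$ by
\[
Y=r\big(d-\theta|p|\big),\qquad\theta=1-\eps^{1/4}.
\]
It is a locally Lipschitz function of $(\xi,r)$. We write $D^+$ for the right derivative in $t$.

\begin{prop}[Monotonicity Formula]\label{Mono}
Let $0\le s\le\beta$ and let $e$ be a unit vector. Assume that at some point of a path,
\[
b=se+O(\eps),\qquad e\cdot p=|p|,\qquad D^+|p|\le e\cdot\dot p+O(\eps E).
\]
Then at that point
\begin{equation}\label{MonoF}
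D^+Y\ge\theta sY+\tfrac14r|p|-C\eps^{1/2}|Y|.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{Evolution},
\[
r^{-1}D^+Y\ge\T(1+s\varphi_e,1-\theta\varphi_e)+\theta sd+(\theta-\dot\theta)|p|-C\eps^{1/2}E.
\]
By \eqref{Dominant}, the first term is at least $\eps^{1/4}S$. We also have $d\ge Y/r$, $\theta-\dot\theta\ge1/2$, and $E\le|Y|/r+2|p|+S$. For $r$ large, the positive terms absorb the parts of the error that involve $S$ and $|p|$.
\end{proof}

The formula also applies to CMC spheres that are unstable, or whose center moves too fast.

\begin{lemma}\label{Alternative}
Let $|\xi|\le\beta r$ and $Y(\xi,r)>0$, with $r$ large. Then at least one of the following holds.
\begin{itemize}
\item[(A)] $\Sigma(\xi,r)$ is a strictly stable CMC sphere, and near $(\xi,r)$ the set $\{p=0\}$ is a smooth curve $r\mapsto\xi(r)$ with $|d\xi/dr|<\beta$.
\item[(B)] There is a velocity $b$ with $|b|\le\beta$ for which $D^+\log Y\ge\beta-C\eps^{1/4}$.
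\end{itemize}
\end{lemma}

\begin{proof}
Let $s=\beta\theta$. Then $\theta s\ge\beta-2\eps^{1/4}$, and every vector of length at most $s+O(\eps)$ has length less than $\beta$. If $p\ne0$, we take $e=p/|p|$ and $b=se$, and \eqref{MonoF} gives (B).

Assume $p=0$. Minimize the quadratic polynomial
\begin{equation}\label{Poly}
b\longmapsto Q(1+b\cdot\varphi,\,1+b\cdot\varphi)
\end{equation}
over the ball $|b|\le s$. Suppose first that some minimizer $b_*=se$ lies on the boundary. Then $Q(1+b_*\cdot\varphi,\varphi)=-\lambda e$ with $\lambda\ge0$. Choose the velocity $b=b_*+O(\eps)$ for which $\psi_f=a(1+b_*\cdot\varphi)$, where $a=1+O(\eps)$. By \eqref{Qp}, $\dot p=a\lambda e+O(\eps|\dot p|)$. Hence $D^+|p|=|\dot p|\le e\cdot\dot p+C\eps E$, and \eqref{MonoF} gives (B).

Otherwise all minimizers are interior. Then the matrix $Q(\varphi^i,\varphi^j)$ is positive definite, so $\Sigma$ is strictly stable. The minimizer $b_*$ is the unique solution of $Q(1+b_*\cdot\varphi,\varphi)=0$. When $p=0$, \eqref{Qp} is linear in $(\dot r,\dot\xi)$ and holds for every tangent vector. It shows that $\dot p=0$ if and only if $\psi_f$ is a multiple of $1+b_*\cdot\varphi$. So the differential of $p$ has rank three, and its kernel is given by a velocity $b_*+O(\eps)$. The implicit function theorem gives (A).
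\end{proof}

\section{Positivity of the Corrected Mass}

To use Lemma \ref{Alternative}, we need one large sphere with $Y>0$. This is the only step that involves the interior of $M$. The classical positive mass theorem does not apply under \eqref{AF}, so we argue directly.

\begin{prop}\label{Positive}
There are arbitrarily large $r$ with $Y(0,r)>0$.
\end{prop}

\begin{proof}
Assume that $Y(0,r)\le0$ for all large $r$. We will show that $M$ is Euclidean.

\smallskip
\noindent\textbf{1. A sequence of very round spheres.} Along the path $\xi=0$, Proposition \ref{Mono} applies with $s=0$. We take $e$ in the direction of $p$, or in that of $\dot p$ when $p=0$. It gives
\[
\dot Y\ge C\eps^{1/2}Y+\tfrac14r|p|\qquad\mbox{a.e.}
\]
The function $\eps^{1/2}$ is integrable in $t$. Using an integrating factor and $Y\le0$, we conclude that $Y$ is bounded and $\int r|p|\,dt<\infty$. By \eqref{ddot},
\[
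\frac{\partial}{\partial t}(rd)\ge\tfrac12rS-C\eps^{1/2}\big(|Y|+r|p|\big).
\]
Since $rd\le r|p|$ and $\liminf r|p|=0$, it follows that $\int rS\,dt<\infty$. So there are spheres $\Sigma_j=\Sigma(0,r_j)$, with $r_j\to\infty$, on which
\[
|p|+\|u\|^2=o(r_j^{-1}),\qquad d\le o(r_j^{-1}).
\]

For the rest of the proof we use the metric $g$ without rescaling. By \eqref{Hexp}, $\min_{\Sigma_j}H\ge2/\varrho_j-o(r_j^{-2})$. Let $\lambda_j$ be the first positive eigenvalue of the Dirac operator of $\Sigma_j$. Its spectrum is symmetric and does not contain $0$. We test its square with $e^{-u/2}$ times a unit Killing spinor of $\gamma_0$. Conformal covariance and \eqref{Low} give
\[
\varrho_j^2\lambda_j^2\le\frac{\av{e^{-u}}_0}{\av{e^u}_0}=1+O(\|u\|^2).
\]
Therefore
\begin{equation}\label{Gap}
\lambda_j-\tfrac12\min_{\Sigma_j}H\le o(r_j^{-2}).
\end{equation}

\noindent\textbf{2. Almost parallel spinors.} Let $\Omega_j$ be the compact region inside $\Sigma_j$. If $M$ is not orientable, we replace $\Omega_j$ by its preimage in the orientable double cover, and $\Sigma_j$ by one of its two lifts. Then $\Omega_j$ is spin and $H\ge0$ on $\partial\Omega_j$. A harmonic spinor $\Psi$ on $\Omega_j$ satisfies
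\begin{equation}\label{Reilly}
\int_{\Omega_j}|\nabla\Psi|^2+\tfrac14R|\Psi|^2=\int_{\partial\Omega_j}(\mathcal D\Psi,\Psi)-\tfrac12H|\Psi|^2,
\end{equation}
where $\mathcal D$ is the Dirac operator of the boundary \cite{HMZ}.

Let $\Xi$ be a $\lambda_j$-eigenspinor on $\Sigma_j$ with $\int_{\Sigma_j}|\Xi|^2=|\Sigma_j|$, extended by zero to the rest of $\partial\Omega_j$. There is a harmonic spinor $\Psi_j$ whose boundary value has component $\Xi$ in the nonnegative spectral subspace of $\mathcal D$. Indeed, this Atiyah--Patodi--Singer problem is elliptic \cite{HMZ}. A solution of the homogeneous adjoint problem has no component in the positive subspace, so by \eqref{Reilly} it is parallel and vanishes on $\Sigma_j$. It is therefore zero.

By orthogonality, $\int_{\Sigma_j}|\Psi_j|^2\ge|\Sigma_j|$. Thus \eqref{Reilly} and \eqref{Gap} give
\[
\int_{\Omega_j}|\nabla\Psi_j|^2\le\Big(\lambda_j-\tfrac12\min_{\Sigma_j}H\Big)|\Sigma_j|\le o(1).
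\]

\noindent\textbf{3. The limit.} By the Kato and Poincar\'e inequalities, the means of $|\Psi_j|$ over two consecutive dyadic annuli of radius about $s$ differ by at most $Cs^{-1/2}\|\nabla\Psi_j\|_{L^2}$. By the trace inequality, the same bound holds between the mean over the last annulus and the quadratic mean over $\Sigma_j$, which is at least $1$. Summing the geometric series, the mean of $|\Psi_j|$ over a fixed annulus is at least $1-o(1)$.

Divide $\Psi_j$ by this mean. By the Poincar\'e inequality, a subsequence converges in $L^2_{\rm loc}$ to a nonzero parallel spinor. So $g$ is Ricci flat, and hence flat. A noncompact complete manifold with nonnegative Ricci curvature and nonempty compact minimal boundary is a product $\partial M\times[0,\infty)$ \cite{Kasue}. Our $M$ has cubic volume growth, so it has no boundary. A complete flat $3$-manifold of cubic volume growth is $\R^3$, which contradicts the hypothesis.
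\end{proof}

\section{The Constant Mean Curvature Foliation}

Consider a path with $|\xi|\le\beta r$, $|b|\le\beta$ and $Y>0$. Along it, $|p|\le2d$. Lemma \ref{Key} gives $(1-\beta)S\le\T(1+b\cdot\varphi,1)\le2S$. So \eqref{ddot} implies, for some $c>0$,
\begin{equation}\label{Hawking}
c\,rS-C\eps^{1/2}rd\le\frac{\partial}{\partial t}(rd)\le C\,rS+C\eps^{1/2}rd.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main}]
\quad

\noindent\textbf{1. Construction of the path.} By Proposition \ref{Positive}, we can start at a point $(0,r_0)$ with $r_0$ large and $Y>0$. Let $t_0=\log r_0$. We extend the path in steps, using Lemma \ref{Alternative} at the initial point of each step.

If (A) holds there, we follow the curve $\{p=0\}$ for a time so short that (A) continues to hold. On such a step $Y=rd$, so $\partial_t\log Y\ge-C\eps^{1/2}$ by \eqref{Hawking}.

If (A) fails, we follow the straight line with the velocity given by (B). After increasing the constant in (B), we can take this step so short that the increase of $\log Y$, from its initial time to any of its later times, is at least $\int(\beta-C\eps^{1/4})\,dt$.

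Let $I$ be the union of the time intervals of the steps of type (B). Since $\eps^{1/4}$ is integrable in $t$, the path satisfies
\begin{equation}\label{Ybound}
\log Y(t)\ge\beta\,\big|I\cap[t_0,t]\big|-C,
\end{equation}
with $C$ independent of the number of steps. If the steps accumulate at a finite time, the path has a limit there because it is Lipschitz. The limit has $Y>0$ by \eqref{Ybound}, and we continue from it. Every step has positive length. By transfinite induction, countably many steps therefore produce a $\beta$-Lipschitz path $\xi(r)$ defined for all $r\ge r_0$. It satisfies $|\xi(r)|\le\beta r$ and \eqref{Ybound}.

\smallskip
\noindent\textbf{2. The foliation.} Let $\Sigma_r=\Sigma(\xi(r),r)$. Property (1) follows from Lemma \ref{LS}. By \eqref{Lapse}, the normal speed is at least $(1-\beta)/2$ for almost every $r$, so the spheres move strictly outward. They leave every compact set, and hence form a Lipschitz foliation of the region outside $\Sigma_{r_0}$.

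Let $\N$ be the complement in $[r_0,\infty)$ of the interior of the set of radii at which (A) holds. Then (2) holds. Up to a countable set, $\log\N$ is contained in $I$.

\smallskip
\noindent\textbf{3. The Hawking mass.} We have $m_H(\Sigma_r)=(\frac12+O(\eps))\,rd\ge Y/3$. So \eqref{BadSet} follows from \eqref{Ybound}. By the lower bound in \eqref{Hawking}, the function $rd\,\exp(C\int_{t_0}^t\eps^{1/2})$ is nondecreasing. Hence $m_H(\Sigma_r)$ has a limit in $(0,\infty]$. Finally, in terms of the metric $g$,
\[
S\le Cr^{-2\tau}+C\int_{\Sigma_r}R\,d\sigma_g.
\]
The upper bound in \eqref{Hawking} and Gronwall's inequality give $rd\le C+C\int_{r_0}^rS(s)\,ds$. The normal speed is bounded below and $\Sigma_r\subset B_{2r}$, so the coarea formula gives \eqref{Growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Critical}]
We use the foliation just constructed. The hypotheses give $S=O(1/r)$. We claim that
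\begin{equation}\label{Small}
S=o(d)\qquad\mbox{as }r\to\infty.
\end{equation}
This is clear if $rd\to\infty$. Otherwise $rd$ has a finite positive limit, and \eqref{Hawking} shows that $\int rS\,dt<\infty$. Now $S$ is comparable to $\tilde S=\av W+\|u\|^2$. By Lemmas \ref{LS} and \ref{Conf} and the bound on $\partial R$, both $\tilde S$ and $\partial_t\tilde S$ are $O(1/r)$. So $r\tilde S$ is integrable and uniformly Lipschitz in $t$, and it tends to zero. This proves \eqref{Small}.

Consider a large leaf with $p=0$. By Proposition \ref{Expansion} and \eqref{Small},
\[
Q(\varphi^i,\varphi^j)=d\,\delta^{ij}+o(d),\qquad Q(1,\varphi^i)=o(d).
\]
So \eqref{Poly} is strictly convex and its minimizer is $o(1)$. By the proof of Lemma \ref{Alternative}, (A) holds at this leaf, with velocity $o(1)$.

By \eqref{BadSet} and \eqref{Growth}, the left hand side of \eqref{BadSet} is $O(\log\log r)$. So there are arbitrarily late steps of type (A). Fix a sufficiently late one. If it were followed by a step of type (B), then by continuity the first such step would start at a leaf with $p=0$. But (A) holds at such a leaf, so the construction would have chosen a step of type (A). Hence $p=0$ and (A) holds on all later leaves. Thus $\N$ is bounded and $d\xi/dr=o(1)$.
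\end{proof}

\section{Examples}

The examples are conformally flat. After blowing down, a CMC sphere must be centered at the barycenter of the energy that it encloses. We distribute the energy so that no ball in the allowed range has this property. For a measure $\mu$ on $\R^3$, let
\[
\mathcal P_\mu(\xi)=\int_{|x-\xi|<1}(x-\xi)\,d\mu(x).
\]

\begin{proof}[Proof of Theorem \ref{Sharp}]
Put $\kappa=1-2\tau\in(0,1)$.

\smallskip
\noindent\textbf{1. A model distribution.} Let $\mu_1=s^{q-1}ds$ on the ray $\{se_1:s>0\}$, let $\mu_2=|x|^{q-3}dx$, and let $\mu=\mu_1+\omega\mu_2$. We claim that for small $\omega>0$, $\mathcal P_\mu$ has no zero with $|\xi|\le\beta$.

The density of $\mu_2$ is radially decreasing. So for $\xi\ne0$, reflection shows that $\mathcal P_{\mu_2}(\xi)$ is a negative multiple of $\xi$. Considering the components orthogonal to $e_1$, we see that any zero of $\mathcal P_\mu$ has the form $\xi=se_1$. For $|s|\le1$,
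\[
\mathcal P_{\mu_1}(se_1)=\frac{(1+s)^q(q-s)}{q(q+1)}\,e_1.
\]
If $s<0$, both measures contribute nonnegative multiples of $e_1$, and the contribution of $\mu_2$ is not zero. If $0\le s\le\beta$, the contribution of $\mu_1$ is bounded away from zero because $q>\beta$. This proves the claim.

There are nonzero smooth transverse traceless tensors of compact support on $\R^3$. For instance, one can take the linearized Cotton--York tensor of a compactly supported perturbation of $\delta$ \cite{Beig}. By adding rescaled translates with disjoint supports, we obtain such tensors $A_*$, supported in $\{1<|x|<2\}$, for which $|A_*|^2dx/16\pi$ is as close as we wish, in the weak sense, to the restriction of $\mu$ to this annulus. Let
\[
\rho_*(x)=\frac1{16\pi}\sum_{k\in\mathbb Z}2^{(q-3)k}|A_*(2^{-k}x)|^2,\qquad\mu^{(\sigma)}=\sigma^{3-q}\rho_*(\sigma x)\,dx.
\]
The measure $\mu$ is homogeneous of degree $q$ and gives no mass to spheres. So as the approximation improves, $\mathcal P_{\mu^{(\sigma)}}$ converges to $\mathcal P_\mu$, uniformly for $\sigma\in[1,2]$ and $|\xi|\le1$. We fix $A_*$ so that
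\begin{equation}\label{NoZero}
\mathcal P_{\mu^{(\sigma)}}(\xi)\ne0\qquad\mbox{for all }\sigma\in[1,2],\ |\xi|\le\beta.
\end{equation}

\noindent\textbf{2. The initial data.} Let $k_0=2$ and $k_j=k_{j-1}^4$. Define
\[
m_k=2^{\kappa k_j+q(k-k_j)}\quad(k_{j-1}<k\le k_j),\qquad A(x)=\sum_{k>k_0}(2^{-3k}m_k)^{1/2}A_*(2^{-k}x).
\]
Since $q\ge\kappa$, we have $m_k\le2^{\kappa k}$. So $A$ is transverse traceless and $\partial^lA=O(|x|^{-1-\tau-l})$ for all $l$. We solve the Lichnerowicz equation
\[
-8\Delta U=|A|^2U^{-7}
\]
on $\R^3$. The constant $1$ is a subsolution. A supersolution is $1+\Phi$, where $\Phi=O(|x|^{-2\tau})$ is the decaying solution of $-8\Delta\Phi=|A|^2$. By elliptic estimates, $\partial^l(U-1)=O(|x|^{-2\tau-l})$. Then $g=U^4\delta$ and $K=U^{-2}A$ form a maximal vacuum initial data set with the required decay. Moreover, $-\Delta U=2\pi\rho$, where $\rho=|A|^2U^{-7}/16\pi$.

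Let $\mathcal R$ be the union over $j$ of the intervals
\begin{equation}\label{Radii}
(1-\kappa/q)k_j+\sqrt{k_j}\le\log_2r\le k_j-\sqrt{k_j}.
\end{equation}
Its upper logarithmic density is at least $\kappa/q$.

\smallskip
\noindent\textbf{3. Blowing down.} Suppose that $r\to\infty$ along a sequence in $\mathcal R$, and that there are CMC surfaces $\Sigma$ for which $\tilde\Sigma=r^{-1}\Sigma$ converges in $C^2$ to the boundary of the unit ball $\mathbb B$ with center $\xi$, $|\xi|\le\beta$. Evaluating the mean curvature away from the origin shows that $rH\to2$.

For $r$ as in \eqref{Radii}, let $\lambda=2^{\kappa k_j}(2^{-k_j}r)^q$. Then $m_k\le\lambda(2^k/r)^q$ for all $k>k_{j-1}$, with equality when $k\le k_j$. Also $\lambda\ge2^{q\sqrt{k_j}}$ and $\sqrt{k_j}=k_{j-1}^2$, so
\begin{equation}\label{Inner}
\frac{\log r}{\lambda}\sum_{k\le k_{j-1}}m_k\to0.
\end{equation}
After passing to a subsequence, $\lambda^{-1}r^3\rho(rx)$ converges locally uniformly away from the origin to the density $\rho_\infty$ of some $\mu^{(\sigma)}$, $\sigma\in[1,2]$. The vector fields $V_r(x)=\lambda^{-1}r^2(\nabla U)(rx)$ satisfy
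\begin{equation}\label{Vbound}
|V_r(x)|\le C\sum_k\frac{m_k}\lambda\left(\frac{2^k}r+|x|\right)^{-2}.
\end{equation}
Since $0<q<2$, they converge locally uniformly away from the origin to
\[
V(x)=-\frac12\int\frac{x-z}{|x-z|^3}\,\rho_\infty(z)\,dz.
\]
The origin contributes nothing to the limits of their integrals, even if it lies on $\partial\mathbb B$. Indeed, for fixed $s\in(0,1)$, \eqref{Inner} and \eqref{Vbound} give
\[
\int_{\tilde\Sigma\cap\{|x|<s\}}|V_r|\le C\sum_k\frac{m_k}\lambda\log\big(1+s^2r^24^{-k}\big)\le Cs^q+o(1),
\]
and the same bound holds for the volume integral over $\{|x|<s\}$.

The first variation of area minus $H$ times volume vanishes under translations. If $\tilde\Omega$ is the region bounded by $\tilde\Sigma$, this says
\[
4\int_{\tilde\Sigma}U(rx)^3V_r\,d\sigma_0=6rH\int_{\tilde\Omega}U(rx)^5V_r\,dx,
\]
where $d\sigma_0$ is Euclidean area. The functions $U(rx)$ are bounded and tend to $1$ away from the origin. In the limit we obtain
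\[
\int_{\partial\mathbb B}V\,d\sigma_0-3\int_{\mathbb B}V\,dx=0.
\]
Apply Green's formula with the function $\frac12(1-|x-\xi|^2)$ to the field of each dyadic piece of $\rho_\infty$, and sum over the pieces. Since $\Delta V=-2\pi\nabla\rho_\infty$, the left hand side equals
\[
-2\pi\int_{\mathbb B}(x-\xi)\rho_\infty\,dx=-2\pi\,\mathcal P_{\mu^{(\sigma)}}(\xi).
\]
This contradicts \eqref{NoZero}.
\end{proof}

\end{document}
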